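\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ninv}{\mathrm{ni}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

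\title[The foliated Sarkisov program and its relations]{On the Sarkisov Program and its relations for arbitrary birational maps of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every birational map between log canonical foliated Mori fiber spaces, of any dimension and rank, is a composition of foliated Sarkisov links. The two spaces need not come from MMPs on a common variety. We also prove that the elementary relations generate all relations between links. Both statements follow from the contractibility of the complex of foliated central models.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A uniruled variety is usually birational to many Mori fiber spaces. The Sarkisov program describes the birational maps between them by generators, the Sarkisov links \cite{HM}, and by relations \cite{Kal,BLZ}.

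For foliations, Mascharak \cite[Theorem 1.1]{Mas} proved that two Mori fiber spaces obtained by running MMPs from one co-rank one F-dlt pair $(\F,\Phi)$ on a $\Q$-factorial threefold, with $\lfloor\Phi\rfloor=0$, are connected by foliated links. Chen, Liu and Wang \cite{CLW} treated MMP-related Mori fiber spaces for algebraically integrable foliations, and for rank one foliations on threefolds. For terminal Mori fiber spaces without a foliation, every birational map comes from two MMPs. The question whether this holds for foliations is raised in \cite[Section 6]{Mas}. It fails already for F-dlt foliations on smooth threefolds (Example \ref{ex2}). In this article we treat all birational maps, in every dimension and rank, and we determine the relations.

We first define the links. Fix a function field of transcendence degree $n$ over $\mathbb C$, with a foliation $\F$ of rank $r$. A \emph{model} is a normal projective variety $X$ with this function field; it carries a foliation $\F_X$. Fix also a finite sum $\Phi$, possibly zero, of non-invariant prime divisors lying on various models, with real coefficients in $[0,1]$. Let $\Phi_X$ be the part of $\Phi$ which is a divisor on $X$.

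A \textbf{foliated Mori fiber space} is a contraction $X\to S$ from a $\Q$-factorial klt model such that $(\F_X,\Phi_X)$ is log canonical (lc), $\dim S<n$, $\rho(X/S)=1$, and $-(K_{\F_X}+\Phi_X)$ is ample over $S$.

\begin{definition}[cf.\ \cite{SC,BLZ,He}]\label{central}
A \textbf{foliated central model} $X/S$ is a contraction from a $\Q$-factorial model, with $\dim S<n$, such that:
\begin{enumerate}
\item $X$ is of Fano type over $S$;
\item $-(K_{\F_X}+\Phi_X)$ is big over $S$;
\item $(\F_{X'},\Phi_{X'})$ is lc for every birational contraction $X\dashrightarrow X'$ over $S$ to a $\Q$-factorial model.
\end{enumerate}
Its \emph{rank} is $\rho(X/S)$. We identify central models which are isomorphic in codimension one over $S$. We write $X'/S'\le X/S$ if $X\dashrightarrow X'$ is a birational contraction and $X'\dashrightarrow S$ is a morphism factoring through $S'$. This defines a partially ordered set $\PP$, with order complex $|\PP|$.
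\end{definition}

We will see that the central models of rank one are the foliated Mori fiber spaces. A central model $L/R$ of rank two lies above exactly two of them, and the map between these is a \textbf{foliated Sarkisov link}. It is the two-ray game of $L$ over $R$. After small modifications, each side of the game ends with a fibration, or with a divisorial contraction onto a Mori fiber space over $R$. This gives the usual four types I--IV. By (3), the foliated pair is lc at every stage. The links below a central model of rank three form a cycle, called an \textbf{elementary relation}.

\begin{theorem}\label{MT}
Let $n$, $r$, $\F$ and $\Phi$ be arbitrary.
\begin{enumerate}
\item Any two foliated Mori fiber spaces are connected by foliated Sarkisov links.
\item Every closed chain of links is a consequence of the elementary relations and of the cancellation of a link with its inverse.
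\item The complex $|\PP|$ is contractible if it is not empty.
\end{enumerate}
\end{theorem}

Any birational map $X\dashrightarrow Y$ carrying $\F_X$ to $\F_Y$ makes $X$ and $Y$ models of one foliated field, so (1) factors every such map. If there are boundaries, the only requirement is that a divisor lying on both varieties has the same coefficient on both. For terminal varieties without a foliation, (3) is a theorem of He \cite{He}.

For MMP-related spaces the method gives finer control of the intermediate varieties.

\begin{theorem}[cf.\ {\cite[Theorem 1.1]{Mas}}]\label{MT2}
Let $(\F_Z,\Phi)$ be an lc pair on a $\Q$-factorial klt projective variety $Z$. Two Mori fiber spaces obtained by $(K_{\F_Z}+\Phi)$-MMPs are connected by links in which every model is reached from $Z$ by steps of a $(K_{\F_Z}+\Phi)$-MMP.
\end{theorem}

In the setting of \cite{Mas}, all the foliated pairs in these links are therefore F-dlt, by \cite[Lemmas 3.11 and 3.16]{CS}.

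\begin{remark}
For a map which does not come from two MMPs, we prove that the intermediate foliations are lc. We do not claim that they can be chosen F-dlt, or canonical, when the two ends are.
\end{remark}

The proof has three ingredients. The first is a bound for the base locus of $K_\F$ plus a boundary (Theorem \ref{base}), which refines a theorem of Campana and P\u aun \cite{CP}. It converts nef adjoint divisors $(1-t)K_X+tK_\F+\Gamma$ with big boundary into ordinary klt pairs, and so gives the log geography. The MMP for such divisors was developed for algebraically integrable foliations in \cite{C24,C25} and for co-rank one foliations on threefolds in \cite{MV}. Their use in the Sarkisov program is due to \cite{CLW}. The second ingredient is an ascending chain condition in the parameter $t$, of the kind conjectured by M\textsuperscript{c}Kernan. It replaces resolution of foliation singularities. The third is a version of the method of \cite{HM} in which the parameter $t$ and the boundary both vary in a convex set. This is what removes the need for a common MMP.

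\section{Preliminaries}

We use the terminology and results of \cite{BCHM}, and refer to \cite{CS} for foliations. We assume $n\ge2$, the case of curves being trivial. A prime divisor $E$ on some model is identified with its valuation, and $E(G)$ is the order along $E$ of the pullback of $G$. Put $\epsilon(E)=0$ if $E$ is invariant and $\epsilon(E)=1$ otherwise. We write $B=B^{\inv}+B^{\ninv}$ for the invariant and non-invariant parts of a divisor. The two log discrepancies are denoted by
\[
a_{X,B}(E)=1+a(E,X,B),\qquad f_{X,\Delta}(E)=\epsilon(E)+a(E,\F_X,\Delta).
\]
The pair $(\F_X,\Delta)$ is lc if $f_{X,\Delta}(E)\ge0$ for all $E$, exceptional or not.

If $(X,B)$ is klt and $G$ is a fixed $\R$-Cartier divisor on a model, then $|E(G)|\le C\,a_{X,B}(E)$ for a constant $C$ and all $E$. Hence the log discrepancy functions of any two klt pairs on models are comparable. We use this without comment.

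\begin{lemma}\label{PL}
Let $X$ be a $\Q$-factorial klt model. Then $f_X\ge-Ca_X$ for some $C$. On each cone of monomial valuations of an snc pair $(W,T)$ over $X$, the function $f_X$ is rational and piecewise linear.
\end{lemma}

\begin{proof}
The difference $f_X-f_W$ is the order along a fixed $\Q$-divisor, so we may take $X=W$. Let $\xi$ be a local generator of $\det\F_W$. By definition, $-f_W(E)$ is the order of $\xi$ along $E$ as a rational section of $\bigwedge^rT(-\log E)$. Regular forms pull back to regular forms, so this order is at most $E(g)$ for any coefficient $g$ of $\xi$ in local coordinates on $W$. This gives the first claim. Toroidal blow-ups preserve the logarithmic tangent bundle. So for monomial $E$ the order is $\min_I E(g_I)$, where the $g_I$ are the coefficients of $\xi$ in a basis of $\bigwedge^rT_W(-\log T)$.
\end{proof}

For a big $\Q$-divisor $G$ on a smooth model $W$, let $\sigma_E(G)$ be the infimum of $E(G')$ over effective $G'\sim_\Q G$. It is continuous on the big cone \cite{ELMNP}. It is at most the generic Lelong number along $E$ of any closed positive current in $c_1(G)$ \cite{Bou}. For each $\eta>0$ there is a single effective $G'\sim_\Q G$ with
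\begin{equation}\label{unif}
E(G')\le\sigma_E(G)+\eta\,a_W(E)\quad\text{for all }E.
\end{equation}
Indeed, by subadditivity and \cite[Theorem 11.2.21]{Laz}, the base ideal of $|mG|$ has order at most $m\sigma_E(G)+E(G_0)$ for a fixed divisor $G_0$. So we can take $\frac1m$ times a general member, for $m$ large and divisible.

We need the following four results.

\begin{theorem}\label{cited}\
\begin{enumerate}
\item \cite[Theorem 1.3]{CP} Let $(W,D)$ be a projective snc pair with rational coefficients in $[0,1]$. If $K_W+D$ is pseudo-effective, then torsion-free quotients of the orbifold cotangent bundle have pseudo-effective determinant. In particular $K_{\F_W}+D$ is pseudo-effective.
\item \cite[Theorem 1.1]{Bir21} For fixed $\delta>0$, the $\delta$-lc Fano varieties of fixed dimension are bounded.
\item \cite[Theorem 1.8]{Bir19} Let $Y\to X$ be a birational contraction of Fano type. Let $(Y,B)$ be lc, with rational coefficients and $-(K_Y+B)$ nef over $X$. Over a neighbourhood of any point of $X$ there is an lc pair $(Y,C)$ with $C\ge B$ and $N(K_Y+C)\sim0$. Here $N$ depends only on $\dim Y$ and the coefficients of $B$.
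\item \cite[Theorem 1.1]{Xu} On a klt pair, the log canonical threshold of a graded sequence of ideals, if finite, is computed by a quasi-monomial valuation.
\end{enumerate}
\end{theorem}

We apply (4) at the generic point of a subvariety $V$. This reduces to the stated case on the geometric generic fiber of a local map to $\mathbb A^{\dim V}$ which is generically finite on $V$.

The next statement was conjectured by C.~Li and proved by Trusiani \cite{Tru}. We include a short proof.

\begin{lemma}\label{Fujita}
Let $G$ be a big $\Q$-divisor on a smooth model $W$. There are smooth models $p_k:W_k\to W$ and decompositions $p_k^*G\sim_\Q Q_k+R_k$, with $Q_k$ ample and $R_k\ge0$, such that
\[
Q_k^n\to\vol(G),\qquad Q_k^{n-1}\cdot(R_k+K_{W_k/W})\to0.
\]
\end{lemma}

\begin{proof}
We omit pullbacks. Choose an ample $H$ with $H-K_W$ ample, and let $\eps>0$ be small and rational. By the formula for the derivative of the volume \cite[Theorem A]{BFJ}, there is a smooth $V\to W$ with an ample $M$, such that $G-M$ is effective and $L=M+\eps H$ satisfies
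\[
L^n\ge M^n+n\eps M^{n-1}\cdot H\ge\vol(G+\eps H)-o(\eps).
\]
The divisor $L+\eps K_{V/W}$ is $\eps K_V$ plus an ample divisor, so it has a minimal model. Let $Q$ be its positive part on a common resolution $V'$. Both $Q-L$ and $G+\eps H-Q$ are $\Q$-effective. Also $Q^{n-1}$ vanishes on the divisors exceptional over the minimal model. Hence
\[
\eps\,Q^{n-1}\cdot K_{V'/W}=Q^n-Q^{n-1}\cdot L\le\vol(G+\eps H)-L^n=o(\eps).
\]
Fix $c$ with $cG-H$ $\Q$-effective, and take for $Q_k$ small ample perturbations of $Q/(1+c\eps)$, with $\eps\to0$. Then $Q_k^n\to\vol(G)$, and so $Q_k^{n-1}\cdot R_k\to0$ by \cite[Theorem 4.1]{BDPP}.
\end{proof}

\section{Base Loci of Foliated Canonical Divisors}

The proof below applies the Bochner formula to solutions of Monge--Amp\`ere equations, as in Enoki's method \cite{Eno,Gue}. The use of a second, auxiliary equation is in the spirit of \cite{GPT}.

\begin{theorem}\label{base}
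Let $W$ be a smooth model, $D$ an snc $\Q$-divisor with coefficients in $[0,1)$, and $A$ an ample $\Q$-divisor. Suppose that $P=K_W+D+A$ is big. Then $G=K_{\F_W}+D+A$ is big, and for every $E$
\[
\sigma_E(G)\le\sigma_E(P)+a_W(E)-f_W(E).
\]
\end{theorem}

\begin{proof}
Fix $E$. Write $A=A_0+2A_1$ with both summands ample and $A_1$ small. Choose an effective $\Lambda\sim_\Q K_W+D+A_0$. We can make $E(\Lambda)$ as close to $\sigma_E(P)$ as we like. Theorem \ref{cited}(1), applied to $D$ plus a general member of $|A_0|_\Q$, shows that $G$ is big. It remains to prove $\sigma_E(G)\le E(\Lambda)+a_W(E)-f_W(E)$.

For an effective divisor $T=\sum t_iT_i$, choose smooth metrics with $|s_{T_i}|\le1$. Let $\theta_T$ be the resulting curvature form, and put
\[
\ell_T=\sum t_i\log|s_{T_i}|^2,\qquad \ell_{T,\eps}=\sum t_i\log(|s_{T_i}|^2+\eps).
\]
Then $\theta_T+dd^c\ell_T=[T]$ and
\begin{equation}\label{smooth}
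\theta_T+dd^c\ell_{T,\eps}\ge\sum t_i\frac{\eps}{|s_{T_i}|^2+\eps}\,\theta_{T_i}.
\end{equation}
Fix K\"ahler forms $\omega_i\in c_1(A_i)$. Fix a volume form $dV$ with $\Ric(dV)=\omega_0+\theta_D-\theta_\Lambda$, such that $\mu=e^{\ell_\Lambda-\ell_D}dV$ has mass one. Fix a metric on $K_{\F_W}$ with curvature $\theta_\F$, and put $\theta_G=\theta_\F+\theta_D+\omega_0+2\omega_1$. Let $\xi$ be the section of $\bigwedge^rT_W\otimes\mathcal O(K_{\F_W})$ defining $\F$.

\emph{Step 1: the metrics.} Take $W_k,Q_k,R_k$ from Lemma \ref{Fujita}. Put $J=K_{W_k/W}$, and write $dV=e^{\ell_J}dV_k$ with $dV_k$ a volume form on $W_k$. Let $\beta$ be a K\"ahler form on $W_k$. Let $\Xi\subset W_k$ be a divisor containing $J$, $R_k$, and the preimages of $D$, $\Lambda$ and the zeros of $\xi$. Choose a compact $\KK\subset W_k\setminus\Xi$ with $\mu(\KK)>1-1/k$. Below, $\eps$ is small in terms of $k$, and the constants $C$ and $T$ depend on neither $k$ nor $\eps$.

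By Yau's theorem \cite{Yau} there is a K\"ahler form $\omega\in c_1(Q_k)$ with
\[
\omega^n=c_\eps\exp(\ell_{\Lambda,\eps'}+\ell_{J,\eps'}-\ell_{D,\eps})\,dV_k.
\]
We take $\eps'\le\eps$ so small that the exponential is at most $1+e^{\ell_\Lambda+\ell_J-\ell_D}$. This bound lies in $L^p$ for some $p>1$, as $(W,D)$ is klt. Thus $c_\eps\to Q_k^n$ and $\omega^n\to Q_k^n\,\mu$ in $L^1$. On $\KK$ we have
\begin{equation}\label{compare}
C^{-1}\omega^n\le e^{\ell_\Lambda-\ell_{D,\eps}}dV\le C\omega^n.
\end{equation}
By \eqref{smooth} there are functions $e_\eps\ge0$, bounded independently of $\eps$ and tending to $0$ locally uniformly off $\Xi$, such that
\[
\gamma=\omega_0+\theta_D+dd^c\ell_{D,\eps}+e_\eps\beta
\]
satisfies $\gamma\ge0$ and $\gamma\ge\Ric(\omega)$. For fixed $k$, the potentials of $\omega$ are bounded independently of $\eps$ by Ko\l odziej's estimate \cite{Kol}. The Chern--Levine--Nirenberg inequality then bounds $\int|\ell_\Xi|\,\beta\wedge\omega^{n-1}$. Hence
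\begin{equation}\label{error}
\int e_\eps\,\beta\wedge\omega^{n-1}\to0\qquad(\eps\to0).
\end{equation}

Write $\omega+[R_k]=\theta_G+dd^c\varphi$ with $\sup\varphi=0$. Then $\varphi$ is a $\theta_G$-psh function on $W$, so it is uniformly bounded in every $L^p$. Choose a smooth $g$ on $W$ with $1\le g\le1-\varphi$, and $g=1-\varphi$ on $\KK$. Solve on $W$
\[
(\omega_1+dd^c\psi)^n=c'g\,e^{-\ell_{D,\eps}}dV,\qquad\sup\psi=0.
\]
By H\"older's inequality, $g\,e^{-\ell_{D,\eps}}$ is bounded in some $L^p$, $p>1$, uniformly in $k$ and $\eps$. It is also bounded below. So $C^{-1}\le c'\le C$ and $|\psi|\le C$. The form $\alpha=2\omega_1+dd^c\psi$ satisfies $\alpha\ge\omega_1$ and $\alpha^n\ge C^{-1}g\,e^{-\ell_{D,\eps}}dV$.

\emph{Step 2: a bound for $\xi$ on a set of almost full measure.} Off $\Xi$, put
\[
u=\log|\xi|_\omega^2+\ell_{D,\eps}+\psi-\varphi.
\]
The mean curvature of $\bigwedge^rT_{W_k}$ has as eigenvalues the sums of $r$ eigenvalues of $\Ric(\omega)$. These sums are at most $\tr_\omega\gamma$. The Bochner formula therefore gives $\tr_\omega(dd^c\log|\xi|_\omega^2+\theta_\F+\gamma)\ge0$, that is,
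\begin{equation}\label{Bochner}
\Delta_\omega u\ge\tr_\omega\alpha-n-e_\eps\tr_\omega\beta.
\end{equation}
Consider a point of $\KK$ where $\tr_\omega\alpha\le n+1$. There $\alpha\le(n+1)\omega$. Comparing volume forms with \eqref{compare} gives $g\le C$, so $-\varphi\le C$. Also $\omega\ge\omega_1/(n+1)$, so $|\xi|_\omega^2\le C\omega^n/dV\le Ce^{-\ell_{D,\eps}}$. Thus $u\le T$ at such a point. In other words, $\tr_\omega\alpha>n+1$ on $\KK\cap\{u>T\}$.

Let $\chi$ be smooth and convex, zero on $(-\infty,T]$, with $\chi'=1$ on $[T+1,\infty)$. We can view $\xi$ as a twisted $(n-r)$-form and pull it back, so $s_J\xi$ is holomorphic on $W_k$. Moreover $\varphi-\ell_{R_k}$ is smooth. Hence $v=\chi(u)+\ell_J+\ell_{R_k}$ is bounded above. Off $\Xi$, \eqref{Bochner} gives
\[
\Delta_\omega v\ge \mathbf 1_{\KK\cap\{u\ge T+1\}}-n\mathbf 1_{W_k\setminus\KK}-e_\eps\tr_\omega\beta-\tr_\omega(\theta_J+\theta_{R_k}).
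\]
Since $v$ is bounded above and the right side is bounded, the inequality extends across $\Xi$ in the sense of distributions. Integrating it, we get
\[
\frac1n\int_{\KK\cap\{u\ge T+1\}}\omega^n\le\int_{W_k\setminus\KK}\omega^n+\int e_\eps\beta\wedge\omega^{n-1}+Q_k^{n-1}\cdot(J+R_k).
\]
Fix a sufficiently small $\eps$ for each $k$. Write $\varphi_k$ for $\varphi$, and put $U_k=\KK\cap\{u<T+1\}$. By \eqref{error} and Lemma \ref{Fujita}, $\mu(U_k)\to1$. By \eqref{compare} and the definition of $u$,
\begin{equation}\label{point}
e^{\ell_\Lambda-\varphi_k}dV\le C\,|\xi|_\omega^{-2}\,\omega^n\quad\text{on }U_k.
\end{equation}

\emph{Step 3: integrability along $E$.} Let $W'\to W$ be a smooth model on which $E$ is a smooth divisor. Take coordinates $z$ on a small ball around a general point of $E=\{z_1=0\}$. As in Lemma \ref{PL}, some coefficient of $\xi$ in the logarithmic basis is a unit times $z_1^{-f_W(E)}$. Let $I$ be its multi-index, and fix $0<b<1$. Put $\zeta=dz_I$ if $1\notin I$, and $\zeta=|z_1|^b\,dz_I/z_1$ otherwise. Then $|\zeta(\xi)|\ge C^{-1}|z_1|^{b-f_W(E)}$.

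For a large K\"ahler form $\omega'$ on $W'$, the current $\omega_b=\omega'+dd^c|s_E|^{2b}$ is positive and has bounded potentials. On the ball it satisfies $i^{r^2}\zeta\wedge\bar\zeta\le C\omega_b^r$. By the Cauchy--Schwarz inequality,
\[
|\zeta(\xi)|^2|\xi|_\omega^{-2}\omega^n\le|\zeta|_\omega^2\,\omega^n\le C\,\omega_b^r\wedge\omega^{n-r}.
\]
The integral of the last form is at most $[\omega']^r\cdot Q_k^{n-r}\le[\omega']^r\cdot H^{n-r}$, where $H$ is a fixed ample divisor with $H-G$ effective. With \eqref{point}, this bounds the integral of
\[
|z_1|^{2(b+E(\Lambda)+a_W(E)-f_W(E)-1)}e^{-\varphi_k}
\]
over the part of the ball in $U_k$, for Lebesgue measure, independently of $k$.

Pass to a subsequence such that $\varphi_k$ converges almost everywhere to a $\theta_G$-psh function $\varphi_\infty$, and $\sum\mu(W\setminus U_k)<\infty$. By Fatou's lemma, the same expression with $\varphi_\infty$ is integrable on the ball. So the generic Lelong number of $\varphi_\infty$ along $E$ is less than $b+E(\Lambda)+a_W(E)-f_W(E)$. This number is at least $\sigma_E(G)$, and we let $b\to0$.
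\end{proof}

We will use the theorem in the following form.

\begin{proposition}\label{key}
Let $B,\Delta,\Theta$ be effective $\R$-divisors on a $\Q$-factorial model $X$, with $\Delta\ge B^{\ninv}$ and $(X,B+\Theta)$ klt. Put
\[
a=a_{X,B},\qquad f=f_{X,\Delta},\qquad\nu=a-f.
\]
Suppose that $A$ and $K_X+B+\Theta+A$ are ample. Given $\eta>0$ and a finite set $\EE$ of divisors over $X$, there is an effective $G\equiv K_{\F_X}+\Delta+\Theta+A$ such that:
\begin{enumerate}
\item $E(G)\le\nu(E)+\eta\,a(E)$ for all $E$;
\item $E(G)\ge E(\Theta)-f(E)$ for $E\in\EE$.
\end{enumerate}
In particular, $\nu\ge0$.
\end{proposition}

\begin{proof}
It suffices to treat $B=\Delta=0$. Indeed, apply that case to $B+\Theta$, with the components of $B^{\inv}$ added to $\EE$. Then $G\ge B^{\inv}$ by (2), and $G-B+\Delta$ is the required divisor. By slightly increasing $\Theta$ and setting aside a small ample part of $A$, we may assume that both are rational.

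Suppose first that the members of $\EE$ are exceptional. Let $p:W\to X$ be a log resolution on which they appear. Put $D_0=p_*^{-1}\Theta+(1-\delta)\Exc(p)$, and write
\[
K_W+D_0=p^*(K_X+\Theta)+M,\qquad K_{\F_W}+D_0=p^*(K_{\F_X}+\Theta)+M'.
\]
For small rational $\delta$ we have $M\ge0$. Choose a small exceptional $R\ge0$ with $p^*A-R$ ample. Apply Theorem \ref{base} to $D_0+R$ and $p^*A-R$. Here $\sigma_E(P)\le E(M)$, and $a_W(E)-f_W(E)=\nu(E)-E(M)+E(M')$. By \eqref{unif}, there is an effective $G'\sim_\Q K_{\F_W}+D_0+p^*A$ with $E(G')\le\nu(E)+E(M')+\eta a(E)$ for all $E$. Put $G=p_*G'$, so that $p^*G=G'-M'$. Then (1) holds, and for $E\in\EE$
\begin{equation}\label{weak}
E(G)\ge-E(M')\ge E(\Theta)-f(E)-1.
\end{equation}

Now let $\EE$ be arbitrary. Realize $E\in\EE$ on a smooth model, and let $H$ be a general very ample divisor there. Let $E_k$ be the monomial valuation with weights $(k,1)$ at a component of $E\cap H$. Then $E_k(\Theta)\ge kE(\Theta)$, and $f(E_k)\le kf(E)+C$ by Lemma \ref{PL}. Also $E_k(G)\le kE(G)+C$ for all effective $G$ in our class. This is because $E_k(G)-kE(G)$ is at most a coefficient of the effective divisor $(G-E(G)E)|_E$, whose degree is bounded. Applying \eqref{weak} to the divisors $E_k$ and dividing by $k$, we obtain (1), and (2) up to an arbitrarily small error.

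To remove the error, fix an effective divisor $H_0$ containing the centers of $\EE$, and a small $\delta>0$. Apply what we have proved to $A-\delta H_0$ and $\eta/2$, and add $\delta H_0$ to the result.
\end{proof}

\section{Log Geography of Adjoint Divisors}

Let $X$ be a $\Q$-factorial klt model and $0<t<1$. Put $K_t=(1-t)K_X+tK_{\F_X}$. We call an effective $\R$-divisor $\Gamma$ \emph{uniformly $t$-klt} if, for some $\delta>0$ and all $E$,
\[
(1-t)a_X(E)+tf_X(E)-E(\Gamma)\ge\delta\,a_X(E).
\]
This property is kept when we add a small multiple of an effective divisor. It is also kept when we add a general representative, with small coefficients, of any ample class.

\begin{lemma}\label{BPF}
Suppose that $\Gamma$ is big and uniformly $t$-klt, and that $H=K_t+\Gamma$ is nef. Then there is a klt pair $(X,\Theta)$ with $\Theta\ge\Gamma/2$ and $K_X+\Theta\equiv H/(1-t)$.
\end{lemma}

\begin{proof}
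Write $\Gamma\equiv\Gamma'+A$, with $A$ ample and $\Gamma'\ge\Gamma/2$ uniformly $t$-klt. Put $\Delta=\Gamma'^{\,\ninv}$ and $B=\Delta+\Gamma'^{\,\inv}/(1-t)$. Then $B\ge\Gamma'=(1-t)B+t\Delta$. If $s\in[0,1]$ and $(X,sB)$ is klt, the last assertion of Proposition \ref{key} gives
\[
a_{X,sB}\ge(1-t)a_{X,sB}+tf_{X,s\Delta}\ge\delta a_X.
\]
So the set of such $s$ is closed as well as open, and $(X,B)$ is klt. In the notation of Proposition \ref{key}, $a-t\nu\ge\delta a$.

We construct $\Theta_j\ge0$ with $(X,B+\Theta_j)$ klt and $P_j=K_X+B+\Theta_j$ nef. Take $\Theta_0$ general and sufficiently ample. Given $\Theta_j$, apply Proposition \ref{key} with the ample class $A/t$ and $\eta=\delta/2$, and put $\Theta_{j+1}=tG$. The new pair is klt by (1), and $P_{j+1}\equiv H+tP_j$ is nef.

Thus $P_j$ converges to $P_\infty=H/(1-t)$. For large $j$, the class $A+t(P_\infty-P_j)$ is ample. Using it in place of $A$ in the next step gives $P_{j+1}\equiv P_\infty$.
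\end{proof}

\begin{theorem}\label{MMP}
Let $W$ be a $\Q$-factorial klt model, $\Gamma$ uniformly $t$-klt, and $A_0,A$ ample. Suppose that $D\equiv K_t+\Gamma+A_0$ is pseudo-effective. Then some $D$-MMP with scaling of $A$ ends with a $\Q$-factorial klt model $X$. Moreover $D_X$ is the pullback of an ample class by a contraction $X\to S$ of Fano type.
\end{theorem}

\begin{proof}
Absorbing $A_0-yA$ into $\Gamma$ for a small $y>0$, we may assume $D=D_y$, where $D_x=K_t+\Gamma+xA$. Fix $x_0>y$ with $D_{x_0}$ ample. Choose $A\ge0$ such that $\Gamma+x_0A$ is uniformly $t$-klt.

Suppose that $D_x$-negative steps lead to a $\Q$-factorial klt model $X$ on which $D_x$ is nef, where $y\le x\le x_0$. By the negativity lemma, the transform of $\Gamma+xA$ is uniformly $t$-klt. Lemma \ref{BPF} gives a klt pair $(X,\Theta)$ with $\Theta\ge\frac x2A_X$ and $K_X+\Theta\equiv D_x/(1-t)$. Put $x'=\max\{y,\,x-(1-t)x/4\}$. Then
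\[
K_X+\Theta-\frac{x-x'}{1-t}A_X\equiv\frac{D_{x'}}{1-t},
\]
and the left side is a klt pair with big boundary. By \cite[Corollary 1.4.2]{BCHM}, its MMP with scaling of $A_X$ ends with $D_{x'}$ nef. The contracted rays are $A$-positive, so they are $D_{x''}$-negative for all $x''\le x'$.

Starting from $x_0$, we reach $y$ in finitely many rounds. On the last model, $D/(1-t)\equiv K_X+\Theta$ is nef, with $(X,\Theta)$ klt and $\Theta$ big. The basepoint-free theorem gives $X\to S$, and $X$ is of Fano type over $S$.
\end{proof}

A \emph{minimal model} of a class $D$ is a $D$-negative birational contraction to a $\Q$-factorial model on which $D$ is nef. Any two are isomorphic in codimension one, and $D$ has the same pullback from both. So $X/S$ above is determined by $D$ up to small modifications over $S$. We write $\pi(D)=X/S$. We use the same notation for relative classes on a variety of Fano type over a base, which is a relative Mori dream space by \cite{BCHM}.

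\begin{lemma}[cf.\ {\cite[Theorem 3.3]{HM}}]\label{geo}
In either situation, let $\pi(D)=X/S$.
\begin{enumerate}
\item Let $D'$ be close to $D$, with image $u\in N^1(X/S)$. Then $D'$ is pseudo-effective if and only if $u$ is, and in that case $\pi(D')=\pi(u)$.
\item If $\pi(D')\le\pi(D)$, then $\pi((1-s)D'+sD)=\pi(D')$ for $0\le s<1$.
\item Let $X\dashrightarrow X'$ be a birational contraction to a $\Q$-factorial model and $X'\to S'$ a contraction, both over $S$. Then $X'/S'=\pi(u)$ for some $u\in N^1(X/S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The finitely many steps leading to $X$ remain $D'$-negative. There are finitely many minimal models $X'$ over $S$. The cone of classes on $X'$ which are nef over $S$ is spanned by finitely many classes semi-ample over $S$. If $D'-D$ lies in this cone and is small, then $\frac12D+(D'-D)$ is semi-ample on $X'$. So $D'$ is semi-ample on $X'$ and defines the same contraction as $u$.

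(2) Write $\pi(D')=X'/S'$. The map to $X'$ is $D$-nonpositive, and $D_{X'}$ is pulled back from a nef class on $S'$.

(3) Take the pullback of an ample class on $S'$, plus the divisors contracted by $X\dashrightarrow X'$.
\end{proof}

\section{Log Canonical Models}

A \emph{triple} $(X,B,\Delta)$ consists of a $\Q$-factorial model $X$, a klt $\Q$-boundary $B$, and a divisor $\Delta\ge B^{\ninv}$ with non-invariant components and coefficients at most one. With $a,f,\nu$ as in Proposition \ref{key}, its \emph{threshold} is
\[
\tau=\inf_E a(E)/\nu(E).
\]
It is positive by Lemma \ref{PL}, and $(\F_X,\Delta)$ is lc exactly when $\tau\ge1$. The threshold of an open set is defined by the divisors whose centers meet it. Let $X_\tau$ be the set of points all of whose neighbourhoods have threshold $\tau$. It is closed, and it is non-empty by quasi-compactness.

\begin{proposition}\label{attain}
Suppose $\tau<1$. Each component $V$ of $X_\tau$ is the center of an exceptional divisor $E$ with $a(E)=\tau\nu(E)$. There is a $\Q$-factorial model $p:Y\to X$ extracting only $E$, such that $(Y,p_*^{-1}B+sE)$ is klt for all $0\le s<1$.
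\end{proposition}

\begin{proof}
Put $\kappa=\tau/(1-\tau)$. Choose an ample $A$ such that $K_X+B+A$ and $L=K_{\F_X}+\Delta+A$ are ample.

\emph{Step 1.} For each finite $\EE$ and $\eta>0$ there is an effective $G\equiv L$ with
\begin{equation}\label{dagger}
E(G)\ge-f(E)\ \ (E\in\EE),\qquad E(G)\le(1-\tau)\nu(E)+\eta a(E)\ \ (\text{all }E).
\end{equation}
To see this, fix $s<\tau$ close to $\tau$ and put $\Theta_0=0$. Let $G_j$ be given by Proposition \ref{key} for $\Theta_j$, with a small error, and put $\Theta_{j+1}=sG_j$. As $\tau\nu\le a$, each pair $(X,B+\Theta_j)$ is klt. With $c_j=1+s+\dots+s^j$, induction gives $G_j\equiv c_jL$ and $E(G_j)\ge-c_jf(E)$ on $\EE$. Take $G=G_j/c_j$ for large $j$.

\emph{Step 2.} Let $\mathcal V$ be the set of $E$ with $a(E)\le-(\kappa+1)f(E)$. Let $\fa_m$ be the largest coherent ideal with $E(\fa_m)\ge-mf(E)$ for all $E\in\mathcal V$. These ideals form a graded sequence. We claim that
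\begin{equation}\label{graded}
E(\fa_\bullet)\le(1-\tau)\nu(E)\quad\text{for all }E.
\end{equation}
Fix a resolution $q:X_0\to X$ and a constant $c$ with $a_{X_0}\le-cf$ on $\mathcal V$. For finite $\EE\subset\mathcal V$ and $G$ as in \eqref{dagger}, let $\mathcal J$ be the multiplier ideal of $(m+c)q^*G$. By its definition, $E(\mathcal J)\ge-mf(E)$ on $\EE$. By subadditivity, $E(\mathcal J)\le(m+c)E(G)$ for all $E$.

Let $H$ be very ample on $X_0$, and let $M$ be Cartier on $X$ with $M-(m+c)L$ ample. Then $\mathcal J\otimes\mathcal O(K_{X_0}+(n+1)H+q^*M)$ is globally generated \cite[Proposition 9.4.26]{Laz}. Fix, independently of $m$, a Cartier divisor $M_0$ and a nonzero section $s_0$ of $q^*M_0-K_{X_0}-(n+1)H$. Multiplying by $s_0$ sends the sections of our sheaf into $H^0(X,M+M_0)$. This space is finite dimensional and independent of $\EE$. So for a large finite $\EE$, a section with order at least $-mf(E)$ along all $E\in\EE$ has this property along all $E\in\mathcal V$. For this $\EE$ our sections lie in $\fa_m$. Hence $E(\fa_m)\le(m+c)E(G)+E(s_0)$ for all $E$, and \eqref{graded} follows.

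\emph{Step 3.} By \eqref{graded}, the log canonical threshold of $\fa_\bullet$ on $(X,B)$ is at least $\kappa$. Every open set meeting $V$ meets the centers of divisors with $a/(-f)$ arbitrarily close to $\kappa$, and these lie in $\mathcal V$. So the threshold is $\kappa$ on each such open set, and therefore at the generic point of $V$.

By Theorem \ref{cited}(4), it is computed there by a quasi-monomial valuation $v$, whose center contains $V$. We may represent $v$ by positive, $\Q$-linearly independent weights on an snc model \cite[Lemma 3.6]{JM}. Near $v$ in this cone, $\nu$ is linear by Lemma \ref{PL}. The order of $\fa_\bullet$ is concave on the cone, so it is continuous near $v$. Hence $a(v)=\kappa v(\fa_\bullet)\le\tau\nu(v)$. The nonnegative linear function $a-\tau\nu$ therefore vanishes near $v$. Let $E$ be a nearby divisorial valuation. Its center contains $V$ and lies in $X_\tau$, so it equals $V$. Since $f(E)<0$, $E$ is exceptional.

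Finally use \eqref{dagger} with $\EE=\{E\}$. For $\kappa'<\kappa$ and small $\eta$, the pair $(X,B+\kappa'G)$ is klt. The log discrepancy of $E$ for this pair is at most $a(E)+\kappa'f(E)$, which tends to $0$ as $\kappa'\to\kappa$. By \cite[Corollary 1.4.3]{BCHM} we can extract $E$. The extraction $Y$ is independent of $\kappa'$, since $-E$ is ample over $X$. Pulling back these pairs gives the last assertion.
\end{proof}

Next we prove a statement about ordinary pairs. The induction between a local and a global assertion follows the pattern of \cite{MP,HMX}.

Let $(X,C)$ be a quasi-projective lc pair with $N(K_X+C)\sim0$, and let $\Sigma$ be its set of lc places. Every other divisor has $a_{X,C}\ge1/N$. Call an effective $\Delta$ \emph{$\Sigma$-lc} if $K_X+\Delta$ is $\R$-Cartier and $a_{X,\Delta}\ge0$ on $\Sigma$. On a log resolution we see that this means that $(X,(1-\mu)C+\mu\Delta)$ is lc for small $\mu>0$.

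Let $\theta>0$, and let $I\subset\R_{\ge0}$ be a DCC set which contains $0,1,\theta$ and is closed under addition. We say that $\Delta$ has \emph{type $(I,\theta)$} if
\[
\Delta=B+\theta Z,\qquad Z=Z_0+\tfrac1q\dv(h)\ge0,
\]
where $B$ has coefficients in $I$, $Z_0$ is an integral divisor, $q$ is a positive integer, and $E(h)=0$ for all $E\in\Sigma$. The last condition means that $(X,C\pm\mu\dv(h))$ is sub-lc for small $\mu$. So it passes to general fibers and is preserved by adjunction, as is the $\Sigma$-lc property. The coefficient of $\Delta$ along a member of $\Sigma$ lies in $I$. The type is kept when we reset such a coefficient to $0$ or $1$, extract members of $\Sigma$, or apply a birational contraction.

\begin{proposition}\label{LG}
Given $d,N,I,\theta$, there is $\eta>0$ such that the following hold whenever $\dim X\le d$ and $\Delta$ has type $(I,\theta)$.
\begin{enumerate}
\item If $X$ is $\Q$-factorial klt and $(1-\eta)\Delta$ is $\Sigma$-lc, then $\Delta$ is $\Sigma$-lc.
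\item If $X$ is projective, $(1-\eta)\Delta\le\Delta'\le\Delta$, $\Delta'$ is $\Sigma$-lc and $K_X+\Delta'\equiv0$, then $\Delta'=\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $d$, for all $N,I,\theta$ at once. The case $d=0$ is trivial.

\emph{Step 1: adjunction.} For small $\eta_0>0$ the following situation is impossible.
\begin{quote}
$(*)$ $X$ is $\Q$-factorial klt, $E$ is a component of $\lfloor C\rfloor$, and $\Delta^\circ$ has type $(I,\theta)$ and does not contain $E$. The divisor $E+s\Delta^\circ$ is $\Sigma$-lc for some $s\in[1-\eta_0,1)$. The normalization $S$ of $E$ has a contraction with positive dimensional general fiber, on which $K_X+E+s\Delta^\circ\equiv0$ and $\Delta^\circ$ is ample.
\end{quote}
Put $C_S=\Diff(C-E)$, with set of lc places $\Sigma_S$. Then $\Diff(s\Delta^\circ)$ is $\Sigma_S$-lc and lies between $s\Diff(\Delta^\circ)$ and $\Diff(\Delta^\circ)$. So $(*)$ contradicts (2) on the fiber, once we know that $\Diff(\Delta^\circ)$ has a type depending only on $N,I,\theta$.

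Write $\Delta^\circ=B+\theta Z$, and let $P\subset S$ be a prime divisor. If $(X,E)$ is not plt at the image of its generic point, then $\Delta^\circ$ misses that point, and the coefficient of $P$ is $1$. Otherwise there is $m$ such that $P$ has coefficient $1-1/m$ in $\Diff(0)$, and $m$ times any Weil divisor is Cartier there \cite[16.6]{K92}. There are two cases.
\begin{itemize}
\item If $P\in\Sigma_S$, then $Z|_S$ and $Z_0|_S$ have the same coefficient along $P$. So $P$ has coefficient $1+(b-1)/m$ in $\Diff(\Delta^\circ)$, with $b\in I$ and $sb\le1$. For small $\eta_0$ the DCC forces $b\le1$.
\item If $P\notin\Sigma_S$, then $m\le N$. So $N!\,Z_0|_S$ is integral along $P$, and $P$ has coefficient $1+(b-1)/m$ in $\Diff(B)$, with $b\in I$.
\end{itemize}
The numbers $1+(b-1)/m$ with $b\in I$, and with $b\le1$ or $m\le N$, form a DCC set. So $\Diff(\Delta^\circ)$ has type $(I',\theta/N!)$ for a fixed $I'$. Its second summand is the part of $\theta Z|_S$ outside $\Sigma_S$.

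\emph{Step 2: proof of (1).} If (1) fails, let $s\in[1-\eta,1)$ be maximal with $s\Delta$ $\Sigma$-lc. Some $E\in\Sigma$ has $a_{X,s\Delta}(E)=0$ and $E(\Delta)>0$. If $E$ lies on $X$, then $1/s\in I$, which is impossible for small $\eta$. Otherwise we extract $E$ alone, which is possible as $X$ is klt and $E\in\Sigma$. The strict transform of $\Delta$ is ample over $X$, and we are in situation $(*)$.

We now fix $\eta_0<1/N$ which works in $(*)$, in (1), and in (2) in lower dimension.

\emph{Step 3: reduction of (2) to Picard number one.} Consider a counterexample with $\eta\le\eta_0$. Put $\Delta''=(1-\mu)C+\mu\Delta'$ with $\mu$ small. Its lc places are lc places of both $C$ and $\Delta'$. Take a $\Q$-factorial dlt modification of $(X,\Delta'')$, and give the new divisors coefficient one in $\Delta$. So we may assume that $X$ is $\Q$-factorial klt.

If $P\ne0$ is effective and supported in $\Delta'$, a $(-P)$-MMP is an MMP for the lc pair $(X,\Delta''-\mu'P)$, with $\mu'$ small. By \cite{BCHM} we can run one which ends with a Mori fiber space on which $P$ is relatively ample. It is crepant for $C$ and $\Delta'$. Take $P=\Delta-\Delta'$. By induction applied to the general fiber, the base is a point.

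Call a counterexample for $\eta$ \emph{$\eta$-bad} if $X$ is $\Q$-factorial klt of Picard number one. Then $X$ is Fano and $K_X+\Delta$ is ample. We must rule out $\eta$-bad examples for small $\eta$.

\emph{Step 4: for each $\delta>0$ there is $\eta(\delta)>0$ such that no $\eta(\delta)$-bad $X$ is $\delta$-lc.} By Theorem \ref{cited}(2), a $\delta$-lc Fano $X$ has a general complete intersection curve $\gamma$ in its smooth locus with $k=-K_X\cdot\gamma$ a bounded integer. We have $Z\cdot\gamma=Z_0\cdot\gamma\in\mathbb Z_{\ge0}$, so $\Delta\cdot\gamma\in I$. But $k<\Delta\cdot\gamma\le k/(1-\eta)$, which contradicts the DCC for small $\eta$. This settles $d=1$, so let $d\ge2$.

\emph{Step 5.} Let $X$ be $\eta$-bad with $\eta\le\eta_0/2$. Let $E\in\Sigma$ have $e:=a_{X,\Delta'}(E)\le\eta$. We construct an $\eta$-bad $X_E$, crepant for $C$ and $\Delta'$, on which $\Delta=E+\Delta^\circ$ and
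\begin{equation}\label{ample}
(2e/\eta_0)E-\Delta^\circ\ \text{ is ample.}
\end{equation}
Extract $E$ if it is exceptional, and give it coefficient one in $\Delta$. The original $\Delta$ is $\Sigma$-lc by (1), so $K+\Delta\equiv\Delta-\Delta'$ stays big. Run a $(-E)$-MMP. As in Step 3, it ends with an $\eta$-bad $X_E$ containing $E$.

On $X_E$ the divisor $E+\Delta^\circ$ is $\Sigma$-lc by (1), and $K+E+\Delta^\circ$ is ample. Then $K+E+(1-\eta_0)\Delta^\circ$ is ample as well, since otherwise some $s$ would give $(*)$. Subtract $K+\Delta'\equiv0$, and use $\Delta'\ge(1-e)E+(1-\eta_0/2)\Delta^\circ$. This gives \eqref{ample}. In particular $e>0$.

\emph{Step 6.} Put $\delta=\eta_0^2/16$, $\eta_1=\min\{\delta,\eta(\delta)\}$ and $\eta=\min\{\eta_1,\eta(\eta_1)\}$. Suppose that $X$ is $\eta$-bad. By Step 4 some divisor has $a_X<\eta_1<1/N$, so it lies in $\Sigma$. Choose $E\in\Sigma$ minimizing $e=a_{X,\Delta'}(E)$; the minimum is attained on a log resolution. Then $e<\eta_1$. Replace $X$ by the $\eta_1$-bad variety $X_E$.

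By Step 4 again, there is $E'\in\Sigma$ with $E'(C)=a_X(E')<\delta$. Put $R=C-E\ge0$. Then $E'(E)<\delta$, and the choice of $E$ gives
\[
e\le a_{X,\Delta'}(E')=E'(C)-E'(\Delta')\le E'(R)+e\,E'(E).
\]
So $E'(R)\ge e/2>0$. Since $R\equiv\Delta'-E\le\Delta^\circ$, \eqref{ample} gives $R\equiv cE$ with $0<c\le2e/\eta_0$. Thus $R/c\equiv E$ has order at least $\eta_0/4$ along $E'$.

Now apply Step 5 to $E'$, with $\delta$ in place of $\eta$. Let $\tilde E$ be the transform of $E$ on $X_{E'}$, possibly zero. By the last paragraph, $\tilde E-(\eta_0/4-\delta)E'$ is pseudo-effective. By \eqref{ample}, $(2\delta/\eta_0)E'-\tilde E$ is ample. Hence $\eta_0/4-\delta<2\delta/\eta_0=\eta_0/8$, a contradiction.
\end{proof}

\begin{theorem}\label{ACC}
Fix $n$ and a finite set of coefficients for $B$ and $\Delta$. Then the thresholds $\tau<1$ of triples satisfy the ascending chain condition.
\end{theorem}

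\begin{proof}
Take a triple with $\tau<1$, and take $E$ and $Y$ from Proposition \ref{attain}. The pair $(Y,p_*^{-1}B+E)$ is lc, its log canonical divisor is anti-ample over $X$, and $Y$ is of Fano type over $X$. Apply Theorem \ref{cited}(3) and push forward. On an affine open set $U$ meeting the center of $E$, we get an lc pair $(U,C)$ with $C\ge B$, $N(K_U+C)\sim0$ and $E\in\Sigma$. Here $N$ is fixed, and we may assume that $NB$ is integral.

Put $\nu_0=a_{X,B}-f_{X,B^{\ninv}}\ge0$. We construct an effective $\Q$-divisor $Z$ on $U$ with
\begin{equation}\label{Z}
E'(Z)=\nu_0(E')\quad\text{for all }E'\in\Sigma.
\end{equation}
Let $g:W\to U$ be a log resolution of $(U,C)$, and let $T=\sum T_j$ be the sum of the lc places on $W$. Then $\Sigma$ consists of the monomial divisorial valuations of $(W,T)$. By Lemma \ref{PL}, after blowing up strata we may assume that $\nu_0$ is linear on each cone. So $\nu_0(E')=E'(R)$ on $\Sigma$, where $R=\sum\nu_0(T_j)T_j$.

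Let $\Theta=(1-\eta)(C-B)$. The klt pair $(U,B+\Theta)$ extends to a $\Q$-factorial projective klt pair. To get one, take a log resolution of the closure in $X$, give the exceptional divisors coefficients close to one, and run an MMP over $X$. Apply Proposition \ref{key} there, with $\Delta=B^{\ninv}$ and $\EE=\{T_j\}$. Restrict to $U$ and add $\eta(C-B)$. We get $G_\eta\ge0$ with $g^*G_\eta\ge R$ and $E'(G_\eta)\le\nu_0(E')+2\eta a(E')$.

The $T_j$ can be extracted on a $\Q$-factorial variety of Fano type over $U$. So $\bigoplus_m g_*\mathcal O_W(-\lceil mR\rceil)$ is finitely generated. Let $Z$ be $\frac1m$ times the divisor of a general element of sufficiently divisible degree $m$. Choose one $E'$ in the interior of each cone. For these we have $E'(R)\le E'(Z)\le\inf_\eta E'(G_\eta)\le E'(R)$. So the effective divisor $g^*Z-R$ contains no stratum of $T$. This proves \eqref{Z}.

Let $L=K_{\F_U}+B^{\ninv}-K_U-B$. By the definition of the discrepancies, $E'(L)-\nu_0(E')$ is an integer for every $E'$. So $g^*L-R$ is integral near the generic points of the strata of $T$. Adding a principal divisor to $L$, we may assume that $g^*L-R$ is zero near these finitely many points. Then $NL$ is integral, and $NZ-NL$ has order zero on $\Sigma$. After shrinking $U$, it has the form $\frac1q\dv(h)$.

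Suppose now that thresholds $\tau_i<1$ increase strictly to $\tau_\infty$. For the $i$-th triple, the divisor
\[
\Delta_i=B+\tau_\infty(\Delta-B^{\ninv}+Z)
\]
has type $(I,\tau_\infty/N)$ for a fixed $I$. On $\Sigma$ its log discrepancy is $a-\tau_\infty\nu$, which is negative at $E$. But the log discrepancy of $(\tau_i/\tau_\infty)\Delta_i$ on $\Sigma$ is at least $a-\tau_i\nu\ge0$. For large $i$ this contradicts Proposition \ref{LG}(1).
\end{proof}

Taking $B=0$ and $\Delta=\Phi_X$, we get the following gap.

\begin{corollary}\label{gap}
There is $\lambda_0>0$, depending on $n$ and the coefficients of $\Phi$, with the following property. If $X$ is a $\Q$-factorial klt model and $f_{X,\Phi_X}+\lambda a_X\ge0$ for some $0<\lambda<\lambda_0$, then $(\F_X,\Phi_X)$ is lc.
\end{corollary}

\begin{corollary}\label{res}
Let $D_0$ be a reduced snc divisor on a smooth model $W_0$, and let $c\in(0,1)$ be rational. There is a $\Q$-factorial model $g:W\to W_0$ such that, for $D_W=g_*^{-1}D_0+\Exc(g)$, the pair $(W,cD_W)$ is klt and $(\F_W,D_W^{\ninv})$ is lc.
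\end{corollary}

\begin{proof}
We consider triples $(X,cD_X,D_X^{\ninv})$, starting with $X=W_0$. If $\tau<1$, pass to the model $Y$ of Proposition \ref{attain}, which again gives a triple. The value of $a-\tau\nu$ at a divisor $E'$ increases by $(1-\tau)(1-c)E'(E)$. So the threshold does not decrease. If it stays the same, Proposition \ref{attain} shows that no component of $Y_\tau$ lies in $E$. As $Y\setminus E\simeq X\setminus V$, the set $Y_\tau$ then has fewer components than $X_\tau$. Hence the threshold increases strictly after finitely many steps. By Theorem \ref{ACC}, we eventually reach $\tau\ge1$.
\end{proof}

\section{The Sarkisov Program}

We begin with three observations on Definition \ref{central}. If $X/S$ is central, then so is every $X'/S'$ as in Lemma \ref{geo}(3) with $\dim S'<n$. A strictly smaller central model has strictly smaller rank. Finally, a foliated Mori fiber space $X/S$ is central. Indeed, $K_{\F_X}+\Phi_X+A$ is the pullback of an ample class on $S$ for some ample $A$. For $t$ close to $1$, its multiple by $t$ is $K_t+t\Phi_X$ plus an ample class, so $X$ is of Fano type over $S$ by Theorem \ref{MMP}. Conversely, a central model of rank one is clearly a foliated Mori fiber space.

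We use McCord's theorem \cite[Theorems 2 and 6]{McC} in the following form. Let $\pi$ be a map from a topological space onto a partially ordered set $\mathcal Q$. If every $\pi^{-1}(\mathcal Q_{\le x})$ is open and contractible, then the space is weakly homotopy equivalent to $|\mathcal Q|$.

\begin{lemma}\label{sphere}
If $x=X/S\in\PP$ has rank $k$, then $\PP_{<x}$ is finite and $|\PP_{<x}|$ has the homotopy type of the sphere $S^{k-2}$.
\end{lemma}

\begin{proof}
Finiteness holds because $X/S$ is a Mori dream space. The pseudo-effective cone in $N^1(X/S)=\R^k$ is convex and has interior points. It is not the whole space, since $\dim S<n$. So its boundary minus the origin has the homotopy type of $S^{k-2}$. By Lemma \ref{geo}(3), $\pi$ maps this set onto $\PP_{<x}$. The preimage of each $\PP_{\le x'}$ is open by Lemma \ref{geo}(1), and star-shaped by Lemma \ref{geo}(2).
\end{proof}

For $k=2$ this gives the two ends of a link, and for $k=3$ the cycle of an elementary relation.

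\begin{lemma}\label{cells}
Let $\mathcal Q\subset\PP$ be closed under passing to smaller elements, with $|\mathcal Q|$ contractible. Then the Mori fiber spaces in $\mathcal Q$ are connected by links in $\mathcal Q$, and the elementary relations in $\mathcal Q$ generate all relations between these links.
\end{lemma}

\begin{proof}
Let $\mathcal Q^k$ be the set of elements of rank at most $k$. The complex $|\mathcal Q^k|$ is obtained from $|\mathcal Q^{k-1}|$ by attaching a cone on $|\PP_{<x}|$ for each $x$ of rank $k$. By Lemma \ref{sphere}, this amounts up to homotopy to attaching a cell of dimension $k-1$. So the graph of links $|\mathcal Q^2|$ is connected, and $|\mathcal Q^3|$ is simply connected.
\end{proof}

Let $W$ be a $\Q$-factorial klt model such that $(\F_W,\Phi_W)$ is lc and $K^W=K_{\F_W}+\Phi_W$ is not pseudo-effective. Let $\Omega_W\subset N^1(W)$ be the set of classes
\[
D=K_{\F_W}+\lambda K_W+\Gamma+A
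\]
such that:
\begin{enumerate}
\item[(a)] $0<\lambda<\lambda_0$, $\Gamma\ge\Phi_W$, and $A$ is ample;
\item[(b)] $f_W(E)+\lambda a_W(E)-E(\Gamma)\ge\delta a_W(E)$ for some $\delta>0$ and all $E$;
\item[(c)] $D-K^W$ is big.
\end{enumerate}
The set $\Omega_W$ is open and convex. With each $D$ it contains the half-open segment $(K^W,D]$. It contains $K^W+A$ for every ample $A$. Condition (b) says that $t\Gamma$ is uniformly $t$-klt for $t=1/(1+\lambda)$, so Theorem \ref{MMP} applies to its pseudo-effective classes.

\begin{theorem}\label{convex}
Let $\Omega$ be either $\Omega_W$ or $K^W+\operatorname{Amp}(W)$. Let $\Omega^\partial$ be the set of its classes which are pseudo-effective but not big. Then $\mathcal Q=\pi(\Omega^\partial)$ is a subset of $\PP$ closed under passing to smaller elements, and $|\mathcal Q|$ is contractible.
\end{theorem}

\begin{proof}
Let $D\in\Omega^\partial$ and $\pi(D)=X/S$. Then $\dim S<n$, and $X$ is of Fano type over $S$. Since $D_X\equiv_S0$, condition (c) shows that $-(K_{\F_X}+\Phi_X)$ is big over $S$. Let $X'$ be as in Definition \ref{central}(3). It is klt, being of Fano type over $S$, and $W\dashrightarrow X'$ is $D$-nonpositive. Choose $A\ge0$ general, so that (b) holds for $\Gamma+A$. Log discrepancies do not decrease from $W$ to $X'$, and $\Gamma+A\ge\Phi_W$. Hence $f_{X',\Phi_{X'}}+\lambda a_{X'}\ge0$. By Corollary \ref{gap}, $(\F_{X'},\Phi_{X'})$ is lc. So $X/S$ is central.

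By Lemma \ref{geo}(1) and (3), $\mathcal Q$ is closed under passing to smaller elements. By Lemma \ref{geo}(1) and (2) and the convexity of $\Omega$, each $\pi^{-1}(\mathcal Q_{\le x})$ is open in $\Omega^\partial$ and star-shaped. So $|\mathcal Q|$ is weakly equivalent to $\Omega^\partial$.

Let $\Omega^+$ be the non-empty convex set of pseudo-effective classes in $\Omega$. For $D\in\Omega^+$, let $s(D)\in(0,1]$ be the least $s$ such that $K^W+s(D-K^W)$ is pseudo-effective. By (c), this class is big for all larger $s$. So $s(D)$ is continuous, and $s(D)=1$ on $\Omega^\partial$. The map $D\mapsto K^W+s(D)(D-K^W)$ is thus a retraction of $\Omega^+$ onto $\Omega^\partial$. Hence $\Omega^\partial$ is contractible.
\end{proof}

\section{Proof of the Main Theorem}

\begin{lemma}[cf.\ {\cite[Lemma 4.1]{HM}}]\label{realize}
Every non-empty finite set of central models lies in $\pi(\Omega_W^\partial)$ for some $W$.
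\end{lemma}

\begin{proof}
For each $X/S$ in the set, choose a klt pair $(X,B)$ with $-(K_X+B)$ ample over $S$. Choose also a minimal model $X^+$ of $-(K_{\F_X}+\Phi_X)$ over $S$. By Definition \ref{central}(3), $(\F_{X^+},\Phi_{X^+})$ is lc. Fix a rational $c\in(0,1)$ such that $a_{X,B}>1-c$ for all these pairs.

Let $W_0$ be a smooth model dominating all $X$ and $X^+$. We choose it with a reduced snc divisor $D_0$ which contains the exceptional divisors, the transforms of the divisors $B$, and the components of $\Phi$. Let $W$ be given by Corollary \ref{res}. Then $(\F_W,\Phi_W)$ is lc, and $K^W$ is not pseudo-effective by Definition \ref{central}(2).

Fix $X/S$, and let $p:W\to X$ and $q:W\to X^+$ be the two morphisms. Write
\[
K_{\F_W}+\Delta_0=q^*(K_{\F_{X^+}}+\Phi_{X^+}).
\]
Let $\Delta$ be the coefficientwise maximum of $\Delta_0$ and $\Phi_W$. Then $\Delta\le D_W^{\ninv}$, since the pair on $X^+$ is lc. The map $X\dashrightarrow X^+$ is $-(K_{\F_X}+\Phi_X)$-negative, so $p_*\Delta_0\ge\Phi_X$. Hence $\Delta-\Delta_0$ is effective and $p$-exceptional.

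Put $B_W=p_*^{-1}B+c\Exc(p)\le cD_W$. By the choice of $c$, the divisor $R=K_W+B_W-p^*(K_X+B)$ is effective, with support $\Exc(p)$. Let $H$ be the pullback of a sufficiently ample divisor on $S$. Then $M=H-(K_{\F_W}+\Delta_0)$ and $M'=H-p^*(K_X+B)$ are nef and big. For small $\lambda>0$, consider
\begin{align*}
D&=(K_{\F_W}+\Delta+M)+\lambda(K_W+B_W+M')\\
&=(1+\lambda)H+(\Delta-\Delta_0)+\lambda R.
\end{align*}
The second line shows that $p$ is a minimal model of $D$, and that $\pi(D)=X/S$.

The first line shows that $D\in\Omega_W$. Indeed, $\Delta+\lambda B_W$ satisfies (b), because $(\F_W,\Delta)$ is lc and $(W,B_W)$ is klt. The nef and big class $M+\lambda M'$ is an ample class plus an arbitrarily small multiple of an effective divisor, which we add to $\Gamma$. Condition (c) holds for small $\lambda$, as $\Delta-\Phi_W+M$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
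By Lemma \ref{realize} and Theorem \ref{convex}, every finite subcomplex of $|\PP|$ lies in a contractible subcomplex. So $|\PP|$ is connected and its homotopy groups vanish. This proves (3). Parts (1) and (2) follow from Lemma \ref{cells}.
\end{proof}

In the next proof we compare the Mori fiber spaces of consecutive models, an idea used in \cite{CK}.

\begin{proof}[Proof of Theorem \ref{MT2}]
Let $Z=Z_0\dashrightarrow\dots\dashrightarrow Z_m=X\to S$ be one of the two MMPs. Put $K_i=K_{\F_{Z_i}}+\Phi_{Z_i}$ and $\Omega_i=K_i+\operatorname{Amp}(Z_i)$. The foliated pair on each $Z_i$ is lc, and $K_i$ is not pseudo-effective.

Let $H$ be the pullback to $Z_i$ of a sufficiently ample divisor on the target of the $i$-th extremal contraction. Put $A=(1-\mu)(H-K_i)$ with $\mu>0$ small. Then $A$ is ample, the step is $(K_i+A)$-negative, and the transform $A^+$ of $K_i+A$ on $Z_{i+1}$ is ample. So $Z_{i+1}$ is the unique minimal model of $K_i+A$. By induction and Theorem \ref{MMP}, every $Z_i$ is klt. Thus Theorem \ref{convex} applies to $\mathcal Q_i=\pi(\Omega_i^\partial)$.

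Choose $s\in(0,1)$ with $K_i+sA\in\Omega_i^\partial$. The step is negative for this class. Its transform $(1-s)K_{i+1}+sA^+$ is a positive multiple of a class in $\Omega_{i+1}^\partial$. So $\mathcal Q_i$ and $\mathcal Q_{i+1}$ share a central model, and hence a Mori fiber space. Also $X/S\in\mathcal Q_m$. By Lemma \ref{cells}, $X/S$ is connected to every Mori fiber space of $\mathcal Q_0$ by links in $\bigcup\mathcal Q_i$. The same applies to the other MMP, with the same $\mathcal Q_0$.

Let $L$ be a model appearing in a link of $\mathcal Q_i$. By Lemma \ref{geo}(1) and (3), $L$ is a minimal model of some $K_i+A'\in\Omega_i$ whose transform on $L$ is ample. So the MMP with scaling of $A'$ in Theorem \ref{MMP} ends with $L$. Its rays are $A'$-positive, so they are $K_i$-negative.
\end{proof}

\section{Examples}

There is a simple obstruction to being MMP-related. Suppose that a divisor $E$ on $X$ is exceptional over $Y$ and has $f_Y(E)=0$. Then $X\dashrightarrow Y$ does not come from two MMPs on an lc pair $(Z,\F_Z,\Psi)$, whatever $\Psi$ is. Indeed, $E$ would be a divisor on $Z$ contracted by the MMP to $Y$. This would give $f_Y(E)\ge f_{Y,\Psi_Y}(E)>f_{Z,\Psi}(E)\ge0$.

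\begin{example}\label{ex1}
Let $\F$ be the pencil of lines through a point of $\mathbb P^2$, and let $E\subset\mathbb F_1$ be the exceptional curve over that point. Both $\mathbb P^2/\mathrm{pt}$ and $\mathbb F_1/\mathbb P^1$ are foliated Mori fiber spaces. Since $f_{\mathbb P^2}(E)=0$, the blow-up does not come from two MMPs. It is observed in \cite[Section 6]{Mas} that F-dlt links cannot reach this foliation on $\mathbb P^2$.

On $\mathbb F_1$ the divisor $-K_\F$ is the pullback of a line plus $E$, so it is big. Thus $\mathbb F_1/\mathrm{pt}$ is central of rank two, and the blow-up is a link of type I. On the other hand $(\mathbb P^1\times\mathbb P^1)/\mathrm{pt}$, foliated by one ruling, is not central. So the exchange of the rulings is not a foliated link. The group of birational automorphisms of $\F$ is the de Jonqui\`eres group, and it acts on the contractible complex $|\PP|$.
\end{example}

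\begin{example}\label{ex2}
Let $\mathcal G$ be a foliation with reduced singularities on a smooth projective surface $T$, and let $S\to T$ be the blow-up of one of its singular points. Give $X=S\times\mathbb P^1$ and $Y=T\times\mathbb P^1$ the pullback foliations. Then $X/S$ and $Y/T$ are foliated Mori fiber spaces on smooth threefolds, with F-dlt foliations of co-rank one. The exceptional divisor of $X\to Y$ is invariant and has discrepancy zero. So the obstruction applies, and \cite[Theorem 1.1]{Mas} does not cover this map. It is the link given by the central model $X/T$ of rank two.
\end{example}

\end{document}
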